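\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\m}{{\mathsf m}}
\newcommand{\Pg}{{\mathsf P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}

\begin{document}
\title[Localization at All Energies in the Plane]{Localization at All Energies for Two-Dimensional Continuum Schr\"odinger Operators with Gaussian Disorder and Arbitrary Background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators in $L^2(\R^2)$ whose potential is an arbitrary bounded function plus a Gaussian field of finite range. If the field fluctuates in every smooth local direction, then the eigenfunction correlators decay exponentially in expectation on every compact energy interval, however weak the disorder. Dynamical and spectral localization follow. The proof takes the conductance comparison recently introduced for the planar lattice Anderson model to the continuum, where local perturbations have infinite rank.
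\end{abstract}
\maketitle

\section{Introduction}

Damanik and Stolz \cite{DS} brought the method of Kunz and Souillard \cite{KS} to the continuum. On the line they obtained exponential dynamical localization at all energies and any disorder, over a large class of non-periodic backgrounds. Scaling theory \cite{AALR} predicts that complete localization persists in dimension two and in no higher dimension. Our aim is to prove a theorem of the Damanik--Stolz type in the plane.

We consider
\begin{equation}\label{model}
H_\omega=-\Delta+W_0+V_\omega,\qquad V_\omega(x)=\sum_{n\in\Z^2}f_n(x-n),
\end{equation}
in $L^2(\R^2)$. The background $W_0$ is any bounded measurable real function. The single-site potentials $f_n$ are i.i.d.\ centered Gaussian random continuous functions supported in $[-r_0,r_0]^2$, where $r_0$ is an integer. We assume:
\begin{equation}\label{rich}
\text{the Cameron--Martin space of $f_0$ contains every $q\in C^\infty$ supported in $[-1,1]^2$.}
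\end{equation}
In other words, adding a test function to $f_0$ gives an equivalent law. An example is $f_0=f\sum_j(1+|j|)^{-p}g_je_j$, where $p>2$, the $g_j$ are independent standard Gaussians, $(e_j)_{j\in\Z^2}$ is the real trigonometric basis of period $2$ with $e_0=1$, and $f\in C_c^\infty$ has no zero in $[-1,1]^2$. Condition \eqref{rich} is unaffected when $V_\omega$ is multiplied by a small constant. Almost surely $V_\omega(x)=O(\sqrt{\log|x|})$, so $H_\omega$ is essentially self-adjoint on $C_c^\infty$.

Let $\chi_x$ be the indicator of the unit square centered at $x\in\Z^2$, and put
$$
\rho(x,y;E_{max})=\E\Big(\sup\big\{\|\chi_xg(H_\omega)\chi_y\|:\ g\text{ Borel},\ |g|\le1_{[-E_{max},E_{max}]}\big\}\Big).
$$

\begin{theorem}\label{main}
For every $E_{max}$ there are $C,c>0$, depending only on $E_{max}$, $\|W_0\|_\infty$ and the law of $f_0$, such that
$$
\rho(x,y;E_{max})\le Ce^{-c|x-y|}\qquad\text{for all }x,y\in\Z^2.
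$$
\end{theorem}

Taking $g(E)=e^{-itE}1_{[-E_{max},E_{max}]}(E)$ gives dynamical localization. The standard argument, for which see \cite{AENSS}, gives the spectral type.

\begin{coro}
Almost surely, $H_\omega$ has pure point spectrum and a basis of exponentially decaying eigenfunctions.
\end{coro}

The model includes stationary and isotropic fields.

\begin{coro}
The same conclusions hold if $V_\omega$ is the stationary centered Gaussian field with covariance $C_0\cdot(k*k)$. Here $C_0$ is any H\"older continuous covariance whose spectral density is bounded below by $c(1+|p|)^{-N}$ for some $c,N>0$, for instance $\varepsilon^2e^{-\|x\|}$, and $0\le k\in C_c^\infty$ is even with $k(0)>0$.
\end{coro}

Indeed, after rescaling, $k>0$ on $[-2,2]^2$. Give $f_0$ the covariance $C_0(x-x')\int_{[0,1]^2}k(x-y)k(x'-y)\,dy$. This dominates the kernel $\bar k(x)C_0(x-x')\bar k(x')$ with $\bar k=k*1_{[0,1]^2}$, which implies \eqref{rich}.

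The work \cite{DS} was prompted by a question of Colding and Deift: can a given operator be made pure point by a small perturbation? The example following \eqref{rich}, with $p$ large, gives an answer in the plane up to a factor $\sqrt{\log}$.

\begin{coro}
Let $W_0\in L^\infty(\R^2)$ be real, and let $\varepsilon>0$ and $k\ge0$. There is a real $V$ with $|\partial^\alpha V(x)|\le\varepsilon\sqrt{\log(2+|x|)}$ for $|\alpha|\le k$ such that $-\Delta+W_0+V$ has pure point spectrum.
\end{coro}

For multi-dimensional continuum models, localization has been proved near spectral edges \cite{CH,AENSS,BK,GK} and, for Gaussian fields, at low energies \cite{FLM,U}. We know of no earlier result covering all energies for a random potential of finite range on $\R^2$. Non-stationary lattice models are treated in \cite{GoK} on $\Z$ and in \cite{Hu} near the spectral edge on $\Z^2$.

The closest work is a preprint of OpenAI \cite{OAI}. Its main theorem is that the Anderson model on $\Z^2$ with uniform site potentials has pure point spectrum at every disorder. It has no background potential and does not assert exponential decay or dynamical localization. We use none of its results, but we owe to it the plan of Sections~\ref{s.ports}--\ref{s.zero}. The following ideas come from there: the scattering energy of a system of absorbing ports and the sign in Lemma~\ref{l.var}(b); a hierarchy of rare resonant cells hidden in the true law; and the combination of adaptive data, logarithmic capacity and a sub-mean inequality to show that the limiting energy vanishes. Ports of this kind go back to B\"uttiker \cite{Bu}.

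The sign just mentioned holds only for perturbations of rank one, and no potential on $\R^2$ has finite rank. We overcome this by closing each port through an infinite cascade of shrinking bumps (Lemma~\ref{l.close}). The resulting errors are controlled by a dichotomy between two kinds of ports (Lemma~\ref{l.lower}). The cascade requires infinitely many random parameters per cell, and one kind of port requires large values of the potential. For these reasons we do not cover bounded alloy-type potentials. We also obtain no estimate of the localization length.

Section~\ref{s.red} reduces Theorem~\ref{main} to a bound on the conductance of large annuli. Section~\ref{s.ports} introduces the ports, Section~\ref{s.comp} proves the comparison inequality, and Section~\ref{s.zero} deduces the conductance bound. Appendix~\ref{s.A} analyzes the resonators, and Appendix~\ref{s.B} collects standard tools.

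\section{Reduction to a Conductance Bound}\label{s.red}

We absorb the energy into $W=W_0-E$ and write $H=-\Delta+W+V_\omega$. All estimates are uniform for $W$ in a fixed ball of $L^\infty$. From now on $|x|$ is the maximum norm, $D_\varrho$ is a Euclidean disc, and $\|\cdot\|_p$ is a Schatten norm for $p<\infty$.

Our resolvents have the form $G=(H-iA)^{-1}$, with a bounded real \emph{absorption} $A\ge\eta>0$. They satisfy
\begin{equation}\label{ward}
G^\top=G,\qquad \im G=G^*AG=GAG^*,\qquad \|A^{1/2}GA^{1/2}\|\le1.
\end{equation}
For a bounded operator $\sigma$, the \emph{wave} $\psi=G\sigma$ is locally Hilbert--Schmidt. We treat it as a function with values in a Hilbert space and write $\|\psi\|_\Omega=\|1_\Omega\psi\|_2$.

\subsection{Gaussian Coordinates}

Fix a smooth $u\ge0$, positive exactly for $|x|<3/5$, whose translates $u_n=u(\cdot-n)$ sum to one. Then $u=1$ for $|x|\le2/5$. Let $\kappa_j=\kappa_0(1+|j|)^{4-m}$ and
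$$
\xi_n(g)=u_n\sum_j\kappa_jg_je_j(\cdot-n),\qquad N(g)=\sup_j\frac{|g_j|}{1+|j|}.
$$
Let $\Pg$ be the law of an i.i.d.\ standard Gaussian sequence $g$.

\begin{lemma}
For suitable $m\ge8$ and $\kappa_0>0$ we have $V_\omega=\sum_n(U_n+\xi_n(g_n))$, where all $U_n$ and $g_n$ are independent, $g_n$ has law $\Pg$, $U_n$ is supported in $|x-n|\le r_0$, and $\|U_n\|_\infty$ has Gaussian tails.
\end{lemma}

\begin{proof}
By \eqref{rich} and the closed graph theorem, the Cameron--Martin norm of a test function is bounded by some $C^k$ norm. So we can arrange that the functions $h_j=\kappa_jue_j$ have Gram matrix $K\le1$ in the Cameron--Martin space. Add to their Paley--Wiener integrals an independent Gaussian sequence with covariance $1-K$. The result $g$ has law $\Pg$, and $\E(f_0g_j)=h_j$. Hence $U_0=f_0-\xi_0(g)$ is independent of $g$. Fernique's theorem gives the tails.
\end{proof}

Note that $|\xi_n(g)|\le CN(g)u_n$. Let $q=tu_n+q_0$, where $q_0$ is supported in $|x-n|\le0.55$, and put $\|q\|=|t|+\|q_0\|_{C^m}$. Then $q=\xi_n(\hat q)$ with $\sum(1+|j|)|\hat q_j|\le C\|q\|$. Therefore
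\begin{equation}\label{cm}
\text{on $\{N\le M\}$, translation by $\hat q$ changes $\Pg$ by a factor at most }e^{C\|q\|(M+\|q\|)}.
\end{equation}
We call $\kappa_0g_{n,0}$ the \emph{shift variable} of cell $n$. The mean of the shift variables over a finite set $J$ is Gaussian and independent of their differences. We call it the coefficient of $\sum_{n\in J}u_n$.

\subsection{Absorbing Rings}

For $1\le\lambda\le R$ let
$$
b_R=\frac\lambda R\sum_{R\le|n|\le2R}u_n.
$$
Call this ring \emph{regular} if there is a smooth cutoff $0\le\vartheta\le1$ with the following properties. It equals $1$ for $|x|\le R+3$ and $0$ for $|x|\ge2R-3$, it obeys $|\nabla\vartheta|+|\Delta\vartheta|\le C_1/R$, and the potential is bounded by $C_1$ within distance one of $\supp\nabla\vartheta$.

For large fixed $C_1$, with probability tending to one as $R\to\infty$, the ring is regular for all potentials within uniform distance one of $W+V_\omega$. To see this, call a site bad if $|W+V_\omega|>C_1-1$ somewhere within distance $2$. Then take $\vartheta=\sum_n(1-\mathsf d(n)/\max\mathsf d)u_n$, with $\mathsf d$ from Lemma~\ref{l.perc}.

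\begin{lemma}\label{l.ring}
Suppose that the ring is regular, that $b_R\le A\le C$, and that $\sigma$ is supported on one side of the ring. Let $G'=(H'-iA')^{-1}$ arise from $G$ by any change of potential and absorption on the other side. If $0\le a\le A'$ is supported on that other side, then
$$
\|a^{1/2}G'\sigma\|_2\le C\lambda^{-1}\|b_R^{1/2}G\sigma\|_2,\qquad \|b_R^{1/2}G'\sigma\|_2\le C\|b_R^{1/2}G\sigma\|_2.
$$
\end{lemma}

\begin{proof}
Replacing $\vartheta$ by $1-\vartheta$ if necessary, assume $\vartheta\sigma=\sigma$. With $\psi=G\sigma$ we have $G'\sigma=\vartheta\psi+G'[\Delta,\vartheta]\psi$. Caccioppoli's inequality gives $\|b_R^{-1/2}[\Delta,\vartheta]\psi\|_2\le C\lambda^{-1}\|b_R^{1/2}\psi\|_2$. Now use \eqref{ward}.
\end{proof}

Define the transmission between two rings by
$$
\tau_R=\Big\|b_R^{1/2}\Big(-\Delta+(W+V_\omega)1_{R-1\le|x|\le16R+1}-i(\eta+b_R+b_{8R})\Big)^{-1}b_{8R}^{1/2}\Big\|_2.
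$$
Sections~\ref{s.ports}--\ref{s.zero} are devoted to the following bound.

\begin{prop}\label{p.cond}
For all $\lambda\ge1$ and $\delta>0$, $\ \lim_{R\to\infty}\limsup_{\eta\to0}\sup_W\PP(\tau_R>\delta)=0$.
\end{prop}

It implies decay of the fractional moments $\Gamma(x,y)=\E\|u_x^{1/2}(H-i\eta)^{-1}u_y^{1/2}\|_2^{1/4}$.

\begin{prop}\label{p.fm}
For all sufficiently small $\eta$ we have $\Gamma(x,y)\le Ce^{-c|x-y|}$.
\end{prop}

\subsection{Proof of Proposition~\ref{p.fm} and Theorem~\ref{main}}

In this subsection $G=(H-i\eta)^{-1}$.

\emph{Step 1: decay faster than any power.} Let $x=0$ and $b^k=b_{8^k}$ for $k_0\le k\le k_1$, where $k_1$ is maximal with $8^{k_1+1}\le|y|$. The coefficient $t_k$ of $b^k$ is Gaussian with variance comparable to $\lambda^{-2}$. Let $G_k$ be the resolvent obtained by adding the absorption $u_0$ and replacing $t_{k_0},\dots,t_k$ by $-i$. Put
$$
A_k=u_0+\sum_{j=k_0}^kb^j,\qquad P_k=\|A_k^{1/2}G_ku_y^{1/2}\|_2.
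$$
Let $\tau_k'=\min(1,\tau_{8^{k-1}})$, evaluated at $t_{k-1}=t_k=0$, if $k>k_0$ and both rings are regular for that potential. Otherwise let $\tau'_k=1$.

With $K=(b^k)^{1/2}G_ku_y^{1/2}$, the resolvent identity gives
\begin{align*}
A_{k-1}^{1/2}G_{k-1}u_y^{1/2}&=A_{k-1}^{1/2}G_ku_y^{1/2}-(t_k+i)A_{k-1}^{1/2}G_{k-1}(b^k)^{1/2}K,\\
A_{k-1}^{1/2}G_{k-1}(b^k)^{1/2}&=A_{k-1}^{1/2}G_k(b^k)^{1/2}\big(1-(t_k+i)(b^k)^{1/2}G_{k-1}(b^k)^{1/2}\big).
\end{align*}
If $\tau_k'<1$, Lemma~\ref{l.ring} bounds $\|A_{k-1}^{1/2}G_ku_y^{1/2}\|_2$ by $CP_k/\lambda$. Applied to each of the two rings, it also bounds $\|A_{k-1}^{1/2}G_k(b^k)^{1/2}\|_2$ by $C\tau'_k$. We average over $t_k$, using Lemma~\ref{l.avg}(b) in this case and Lemma~\ref{l.avg}(a) if $\tau_k'=1$:
$$
\E_{t_k}P_{k-1}^{1/2}\le X_kP_k^{1/2},\qquad X_k=C\lambda^{-1/2}+C_\lambda(\tau_k')^{1/2}.
$$
The $X_k$ do not depend on any $t_j$, and those of equal parity are independent. Lemma~\ref{l.apriori} gives $\E P_{k_1}^2\le C$. By H\"older's inequality,
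$$
\E P_{k_0-1}^{1/2}\le C\prod_k(\E X_k^4)^{1/4}.
$$

By \eqref{ward}, setting $t_{k-1}=t_k=0$ changes $\tau_{8^{k-1}}$ by at most a factor $(1+|t_{k-1}|)(1+|t_k|)$. So by Proposition~\ref{p.cond}, the factors with $k>k_0$ are as small as we like if we take $\lambda$ large, then $k_0$ large, then $\eta$ small. Finally, $\|u_0^{1/2}Gu_y^{1/2}\|_2\le(1+\|u_0^{1/2}Gu_0^{1/2}\|)P_{k_0-1}$. Lemma~\ref{l.apriori} and translation now give, for every $B$,
\begin{equation}\label{poly}
\limsup_{\eta\to0}\sup_{W,x}\Gamma(x,x+y)\le C_B|y|^{-B}.
\end{equation}

\emph{Step 2: exponential decay.} We resample as in \cite{AENSS}. Let $|x-y|\ge2L$, $J=\{n:||n-x|-L|\le2r_0+3\}$ and $b=\sum_Ju_n$. The \emph{shell variables} are the $g_n$ with $n\in J$ and the $U_n$ with $||n-x|-L|\le r_0+3$. The other variables split into inner and outer ones.

Let $G_1$ keep the inner variables and $G_2$ the outer ones. In each, replace all remaining variables by independent copies, conditioned on $N(g_n),\|U_n\|_\infty\le L$ in the shell. Then $G_1$, $G_2$ and the original shell variables are independent. For large $L$, the law of $G_j$ is at most twice that of $G$.

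Choose a cutoff $\vartheta_1$ falling from $1$ to $0$ between radii $L-2$ and $L-1$ about $x$, and $\vartheta_2$ rising from $0$ to $1$ between $L+1$ and $L+2$. With $x_1=x$ and $x_2=y$,
$$
Gu_{x_j}^{1/2}=\vartheta_jG_ju_{x_j}^{1/2}+Gb^{1/2}K_j,\qquad \|K_j\|_2\le C(M+L)\|b^{1/2}G_ju_{x_j}^{1/2}\|_2,
$$
where $M$ is the size of the original shell variables. The $K_j$ are affine in the coefficient of $b$, and $\vartheta_2K_1=0$. Hence $u_y^{1/2}Gu_x^{1/2}=K_2^\top b^{1/2}Gb^{1/2}K_1$, and Lemma~\ref{l.avg}(b) gives
$$
\Gamma(x,y)\le L^C\max_{n\in J}\Gamma(x,n)\,\max_{n\in J}\Gamma(n,y).
$$
By \eqref{poly}, for one large $L$ and all small $\eta$, the product of the first two factors is below $1/2$. Since $\Gamma$ is bounded, iteration proves Proposition~\ref{p.fm}.

\emph{Step 3: correlators.} We follow Graf \cite{Gr}. Let $t$ be the coefficient of $b=\sum_{|n-x|\le1}u_n$, and let $G'$ be the resolvent with $t$ replaced by $-i$. Then $Z=\|u_z^{1/2}G'b^{1/2}\|$ is independent of $t$, and $Z\le(2+|t|)\|u_z^{1/2}Gb^{1/2}\|$. The resolvent identity and \eqref{ward} give
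$$
\eta\|u_z^{1/2}Gu_x^{1/2}\|^2\le C\min(1,Z^2)(1+t^2)\big(1+\tr(u_x\im G)\big).
$$
Average over $t$ by Lemma~\ref{l.apriori}, then use H\"older's inequality and Proposition~\ref{p.fm}. This yields $\eta\,\E\|u_z^{1/2}Gu_x^{1/2}\|^2\le Ce^{-c|x-z|}$, uniformly for $|E|\le E_{max}+1$.

For continuous $g$ supported in that interval, $g(H_\omega)=\lim_{\eta\to0}\frac\eta\pi\int g(E)G^*G\,dE$. Insert $\sum_zu_z$ between the resolvents, and apply Cauchy--Schwarz and Fatou. This bounds the expected supremum over continuous $|g|\le1$. The supremum over Borel functions is no larger, by strong approximation. Theorem~\ref{main} follows. \qed

\section{Elementary Results for Systems of Ports}\label{s.ports}

\subsection{The Scattering Energy}

Suppose $A=\sum_na_n$, where each \emph{port} $a_n\ge0$ is a real operator in $L^2(\supp u_n)$. Let $Y(v_n)=\sum_na_n^{1/2}v_n$. By \eqref{ward}, $S=1+2iY^*GY$ is symmetric and unitary. Put $c_{nn'}=4\|a_n^{1/2}Ga_{n'}^{1/2}\|_2^2$, so that $\sum_{n'}c_{nn'}=4\tr(a_n\im G)$. For finitely supported real data $F$ on $\Z^2$ define
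$$
\Q(F)=\tfrac12\sum_{n,n'}c_{nn'}|F_n-F_{n'}|^2=\tfrac12\|[S,F]\|_2^2,\qquad \D(F)=\sum_{|n-n'|=1}|F_n-F_{n'}|^2.
$$
For vector-valued data we sum over components, so increments are measured in the Euclidean norm. The bilinear form of $\Q$ is written $\Q(F,\phi)$.

\begin{lemma}\label{l.var}
Fix $n$, and put $\hat F=F-F_n$ and $\Psi(P)=\|P^{1/2}GY\hat F\|_2^2$. Consider changes of $H$ by real symmetric operators in $L^2(\supp u_n)$, together with changes of $a_n$.

{\rm(a)} If $H-iA$ varies by $P\,d\zeta$ with $P\ge0$ real, then $|d\Q(F)|\le4\Psi(P)|d\zeta|$.

{\rm(b)} If $G$ changes to $G-X\psi\psi^\top$, with a fixed vector $\psi$ and a bounded random number $X$, then the expected change of $\Q(F)$ is at most $4|\E X|\,\|\hat FY^*\psi\|^2$.
\end{lemma}

\begin{proof}
Let $S_o$ be the compression of $S$ to the other ports. By unitarity,
$$
\Q(F)=\tfrac12\|[S_o,\hat F]\|_2^2+\tr\hat F(1-S_o^*S_o)\hat F.
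$$
Since $S_o$ is symmetric, a trace class change $\Sigma$ of $S_o$ changes this by
$$
-2\,\mathrm{Re}\tr(\hat F\Sigma\hat FS_o^*)-\tr(\hat F\Sigma\hat F\Sigma^*).
$$
This gives (a). In (b) we have $\Sigma=-2iXvv^\top$, where $v$ is the restriction of $Y^*\psi$. The last trace then equals $4|X|^2\langle v,\hat Fv\rangle^2\ge0$.
\end{proof}

\subsection{Hiding Ports in the Gaussian Law}

Let $\rho_k=2^{-k/(2m+6)}$. An \emph{absorber} at $n$ of width $\varrho$ and depth $k_0$, and its \emph{closing potential}, are
\begin{equation}\label{cascade}
a=\sum_{k\ge k_0}\sum_z2^{-k}\beta_{k,z},\qquad q=\sum_{k\ge k_0}\sum_zX_{k,z}\beta_{k,z},\qquad \beta_{k,z}=u\Big(\frac{\cdot-n-z}{\rho_k}\Big).
\end{equation}
Here $z$ runs over the points of $\rho_k\Z^2$ with $|z|\le\varrho-1/k$. The $X_{k,z}$ are independent centered Cauchy variables of width $2^{-k}$, replaced by zero when their modulus exceeds $y_k=2^{-k}\rho_k^{-3}$. For large $k_0$ we have $\|a\|_{C^m},\|q\|_{C^m}\le1$ and $a\le2^{1-k_0}$, while $a\ge2^{-k_0}$ for $|x-n|\le\varrho-2/k_0$.

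We shall fix a large constant $M_1$, then a small radius $r<1/30$, and then a large $T_0$. Let $\theta_n$ be a smooth cutoff equal to $1$ on $n+D_{6r}$ and supported in $n+D_{7r}$. For integer $T\ge T_0$ we define two sub-probability laws for the potential and the absorber of cell $n$.

\emph{Plain port.} The potential is $\xi_n(g)$, with $g$ distributed by $\Pg$ restricted to $\{N\le\log T\}$. The absorber has width $0.55$ and depth $\lceil\log^2T\rceil$.

\emph{Resonator.} This law is zero unless $\|U_{n'}\|_\infty\le M_1$ for all $|n'-n|\le r_0$. In that case $g$ is distributed by $\Pg$ restricted to $\{N\le M_1\}$, and the potential is
$$
\xi_n(g)+hp_1-\Lambda p_2+q'+t(u_n-\theta_n),\qquad h=T^{1/3}.
$$
The absorber has width $0.6r$ and depth $k_0$, and $t$ is uniform on $[-1,1]$. The remaining objects are specified in Appendix~\ref{s.A}, and here we need only these facts:
\begin{itemize}
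\item $p_1,p_2$ are fixed smooth bumps in $n+D_{6r}$;
\item $(\Lambda,k_0)$ is determined by $W$, the $U_{n'}$ above and $g$; it takes at most $e^{C\sqrt h}$ values, with $|\Lambda|\le C$ and $k_0\asymp\sqrt h$;
\item $q'$ is drawn uniformly from a list of at most $e^{C\log^2T}$ functions supported in $n+D_{6r}$, each of $C^m$ norm at most one.
\end{itemize}

For real $T\ge T_0$ put $w(T)=e^{-\log^3T}$ and $\nu_T=\frac12\big(w(T)\nu^{\rm plain}_{\lfloor T\rfloor}+\nu^{\rm res}_{\lfloor T\rfloor}\big)$. By \eqref{cm}, the coordinates of the potential under $\nu_T$ have law at most
\begin{equation}\label{dens}
e^{CT^{2/3}}\Pg\le e^{T/3}\Pg.
\end{equation}
This holds both before and after the closing potential is added.

Given the $U_n$, we now sample the cells independently. With weight $e^{-T}dT\,\nu_T$, $T\ge T_0$, a cell receives a \emph{mark} $T$, a potential, an absorber, and an independent closing potential. Otherwise it receives only a potential. The law of the latter is chosen so that, once all closing potentials are added, the coordinates have law exactly $\Pg$. This is possible by \eqref{dens}.

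A \emph{mask} is a bounded $1$-Lipschitz function $s:\Z^2\to[T_0,\infty)$. In the \emph{$s$-system}, cell $n$ is \emph{open} if it has a mark $T_n>s(n)$. It then carries its absorber but not its closing potential. Every other cell is \emph{closed} and carries its final potential and no absorber. On the event that a cell is closed, its law lies between $\frac12\Pg$ and $\Pg$. The port $a_n$ is the absorber, if present, plus a deterministic \emph{background absorption} $\eta_nu_n$, where
\begin{equation}\label{floor}
\eta\le\eta_n\le e^{-\sqrt{\sup s}}.
\end{equation}
Unless stated otherwise, $\eta_n=\eta$. We write $\Q_s$ for the energy of the $s$-system.

Let $R_0=r_0+2$. Let $M_n$ be one plus the sum, over $|n'-n|\le R_0$, of $\|U_{n'}\|_\infty$ and of $N(g_{n'})$ or $T_{n'}$, according as $n'$ is closed or open. The potential is bounded by $CM_n$ on $|x-n|\le2$. By \eqref{dens} and Lemma~\ref{l.apriori},
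\begin{equation}\label{weg}
\E\big(M_{n'}^p\tr(u_n\im G)\big)\le C_p,\qquad \E\tr(a_n\im G)\le C(e^{-s(n)/2}+\eta_n).
\end{equation}
The first bound holds with $C_pe^{T/2}$ if cell $n$ is given the law $\nu_T$, and this implies the second. It holds in that form also after the partial closings used below. The constants do not depend on $M_1$.

The embedding of $H^2$ in $L^2$ on a square has finite Schatten $3/2$-norm. So elliptic regularity and \eqref{ward} give $\|Y^*Ga_n^{1/2}\|_{3/2}^2\le CM_n^2(1+\tr(1_{|x-n|\le1}\im G))$, and hence
\begin{equation}\label{ui}
\E\|Y^*Ga_n^{1/2}\|_{3/2}^2\le C,\qquad \E\Big(\sum_{n'}c_{nn'}\Big)^{4/3}\le C.
\end{equation}

\subsection{Screening}

\begin{lemma}\label{l.screen}
Suppose that $s\le s_0$ for $d\le|n-n_0|\le2d$. Let $Y_{in}$ and $Y_{out}$ be the restrictions of $Y$ to $|n-n_0|\le d$ and $|n-n_0|\ge2d$. Obtain $G^{loc}$ by deleting all random potentials and absorbers with $|n-n_0|>3d$, and setting $\eta_n=\eta$ there. Then for every $B$,
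$$
\E\|Y_{out}^*GY_{in}\|_2^2+\E\|Y_{in}^*(G-G^{loc})Y_{in}\|_2^2\le C(s_0,B)d^{-B}.
$$
\end{lemma}

\begin{proof}
Use \eqref{ui} and $\|X\|_2^2\le\|X\|^{1/2}\|X\|_{3/2}^{3/2}$. It then suffices to bound the operator norms by $d^{-B}$ outside an event of probability $Cd^{-B}$, for every $B$.

Let $l=(\log\log d)^{3/5}$. Call a cell good if within distance $l$ there is a plain port with mark in $(s_0,s_0+1)$, and the potential is bounded by $l$ within distance $3l$. Inside the annulus this fails with probability at most $Ce^{-cl^2}$.

Let $\psi=GY_{in}v$ with $\|v\|=1$. We join the port to a good cell $n$ by $Cl^{3/2}$ discs of radius $cl^{-1/2}$ and apply \eqref{three} along this chain. Young's inequality then gives
$$
\|\chi_n\psi\|\le K\|A^{1/2}\psi\|_{|x-n|\le2l}+\tfrac12\max_{|n'-n|\le3l}\|\chi_{n'}\psi\|,\qquad K\le\exp\exp(Cl^{3/2})=d^{o(1)}.
$$
Tile the annulus by blocks of side $\log^3d$. Call a block good if all cells within three block lengths of it are good. The probability of this tends to one. Within one block length of a good block we can iterate the last inequality $\log^2d$ times. By \eqref{weg}, we may assume that $\im G$ and $\im G^{loc}$ have trace at most $d^{B+2}$ on the annulus. The remainder of the iteration is then $O(d^{-\infty})$.

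Apply Lemma~\ref{l.perc} to the blocks. Let $\vartheta_j$ be a smoothed indicator of $\{\mathsf d\le j\}$, for $0\le j<j_1=\max\mathsf d\asymp d/\log^3d$. Its gradient is supported next to good blocks. Green's identity and Caccioppoli's inequality give
$$
J_j:=\int(1-\vartheta_j)A|\psi|^2=\Big|\im\int\bar\psi\,\nabla\vartheta_j\cdot\nabla\psi\Big|\le d^{o(1)}(J_{j-5}-J_{j+5})+O(d^{-\infty}).
$$
Since $J_j\le1$ is decreasing, $J_j=O(d^{-\infty})$ for $j\ge j_1/3$. This bounds the first operator.

It also gives $\|[\Delta,\vartheta_j]\psi\|=O(d^{-\infty})$ for $j=\lfloor j_1/2\rfloor$. The second bound then follows from $G^{loc}Y_{in}v=\vartheta_j\psi+G^{loc}[\Delta,\vartheta_j]\psi$.
\end{proof}

In particular, $\E c_{nn'}\le C(s,B)|n-n'|^{-B}$ for a constant mask $s$. Hence
\begin{equation}\label{init}
\E\Q_{T_0}(F)\le C\D(F).
\end{equation}

\section{Closing Ports Almost Decreases the Energy}\label{s.comp}

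The following comparison is the main technical result of the paper.

\begin{prop}\label{p.comp}
Let $s\le s'$ be masks, let \eqref{floor} hold for $s'$, and let $F$ be deterministic vector-valued data. Then $\E\Q_s(F)\le C\D(F)$. If the data $\tilde F$ are determined by the $s$-system and $|\tilde F_n-\tilde F_{n'}|\le|F_n-F_{n'}|$ for all $n,n'$, then
$$
\E\Q_{s'}(\tilde F)\le\E\Q_s(\tilde F)+\frac{C}{\inf s}\,\D(F).
$$
\end{prop}

Fix a mask $s$ and data $F$. Let $R_1=2R_0$ and $o_n=\max_{|n'-n|\le R_1}|F_{n'}-F_n|$. Define
$$
\sigma_n=Y\,|F-F_n|\,1_{|\cdot-n|>R_1},\qquad \Phi_n(P)=\|P^{1/2}G\sigma_n\|_2^2.
$$
Thus $\Phi_n(a)$ is the weighted flux into $a$ from distant ports, and $\sum_n\Phi_n(a_n)\le\Q(F)$. By \eqref{ward}, with $\Psi$ formed from $\tilde F$ at $n$, and for $|n'-n|\le R_1$,
\begin{equation}\label{recenter}
\Psi(P)\le\Phi_n(P)+o_n^2\tr(P\im G),\qquad \Phi_n(P)\le2\Phi_{n'}(P)+8o_{n'}^2\tr(P\im G).
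\end{equation}
We shall compare both the closing errors and the energy with
$$
\m_n=o_n^2+\E\Phi_n^+(u_n),\qquad \bar\m_n=\sum_{|n'-n|\le R_1}\m_{n'},
$$
where $\Phi_n^+$ is computed with the extra absorption $u_n$. By \eqref{ward}, $\Phi_n^+(u_n)\le4\Phi_n(u_n)\le4\eta^{-1}\Phi_n(a_n)$, so $\sum\m_n<\infty$.

\begin{lemma}\label{l.upper}
{\rm(a)} $\E(M_n\Phi^+_n(u_n))\le C\bar\m_n$, with $C$ independent of $M_1$.

{\rm(b)} Give cell $n$ the plain or the resonator law with mark $T$. Modify its potential and absorber by real operators of norm at most $C$ that act in the square containing the absorber and do not depend on the shift variables. For a resonator, the shift variable means $t$. Then for $0\le a\le a_n$ independent of the shift variables,
$$
\E(M_n^p\Phi_n(a))\le T^{C_p}\bar\m_n.
$$
\end{lemma}

\begin{proof}
Call $U_{n'}$ \emph{near} if $|n'-n|\le R_0$, and call the state of cell $n'$ near if $|n'-n|\le R_1$. Let $\mathcal F$ be generated by the other variables. These are independent of the near $U_{n'}$. Put $b=\sum_{|n'-n|\le R_1}u_{n'}$. Let $\psi^\circ$ be the wave from $\sigma_n$ when the near variables are deleted and $b$ is added to the absorption. Then $Z=\|b^{1/2}\psi^\circ\|_2^2$ is $\mathcal F$-measurable.

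We first show that $\E Z\le C\bar\m_n$. With conditional probability at least $c$, all near cells are closed and all near variables are bounded by $C$. Their total potential is then at most $Cb$ in modulus. By \eqref{ward}, restoring it decreases the flux into $b$ by at most a constant factor. Some $u_{n'}$ receives a fixed fraction of this flux. Use Lemma~\ref{l.avg}(c) to replace the absorption $b-u_{n'}$ by the potential $t(b-u_{n'})$ with $|t|\le1$. By \eqref{cm}, the shifted law is at most $C$ times the original one. Now \eqref{recenter} and \eqref{weg} give the claim.

Next condition on $\mathcal F$. We drop the restrictions on $N(g)$ for plain ports and bound the law of closed cells by $\Pg$. For resonators we bound the law of $t$ by a multiple of a Gaussian. In this larger measure all near shift variables are independent Gaussians of variance $\kappa_0^2$. Their mean $t$ multiplies $b^*=b-\sum\theta_{n'}$, where the sum is over the open near resonators.

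Let $\vartheta$ be a sum of cutoffs, one for each such resonator, equal to $1$ on $n'+D_{7r}$ and supported in $n'+D_{8r}$. Then $b^*=b$ on the support of $1-\vartheta$, and
$$
G\sigma_n=(1-\vartheta)\psi^\circ+G(b^*)^{1/2}(K_0+tK_1),\qquad \|K_j\|_2^2\le C\tilde M^CZ.
$$
Here $K_0$ collects the near potentials and absorbers at $t=0$ and the commutator $[\Delta,\vartheta]\psi^\circ$. The quantity $\tilde M$ is the size of the near variables at $t=0$, marks included. The commutator is bounded by Caccioppoli's inequality, since $r^{-1},M_1\le T_{n'}$ at a resonator.

We have $M_n\le C(\tilde M+|t|)$. All moments of $\tilde M$ are bounded in case (a), and are polynomial in $T$ in case (b). Integrating over $t$ by Lemma~\ref{l.avg}(a) finishes the proof.
\end{proof}

\begin{lemma}\label{l.close}
Suppose that $\tilde F$ does not depend on the closing potential of an open cell $n$. Then closing that cell increases $\Q(\tilde F)$, in conditional expectation, by at most a quantity $\mathrm{Err}_n\ge0$ that does not depend on $\tilde F$. If cell $n$ has law $\nu_T$ and the other cells follow the mask $s$, then
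$$
\E\,\mathrm{Err}_n\le T^{-2}w(T)\bar\m_n+Ce^{T/2}o_n^2.
$$
\end{lemma}

\begin{proof}
We replace the terms $-i2^{-k}\beta_{k,z}$ by $X_{k,z}\beta_{k,z}$ one at a time, in order of increasing $k$. The operators converge in norm, so by Fatou's lemma it suffices to sum the errors.

Fix one step and write $\gamma=2^{-k}$, $\rho=\rho_k$, $\beta$ and $X$ for its data. Throughout the step, layer $k+1$ supplies absorption $\gamma/2$ on the disc $D$ of radius $k^{-3}$ about $n+z$. Let $\phi=\beta/(\int\beta)^{1/2}$ and $\Pi=\phi\phi^\top$, so that $0\le\Pi\le\beta$. We proceed along
$$
-i\gamma\beta\ \longrightarrow\ -i\gamma\Pi\ \longrightarrow\ X\Pi\ \longrightarrow\ X\beta.
$$

On the first and third arrows we interpolate linearly. The wave $\psi=G\sigma_n$ obeys $\|\Delta\psi\|_D\le CM_n\|\psi\|_D$. By the Poincar\'e, H\"older and Sobolev inequalities,
$$
\Phi_n(\beta-\Pi)=\min_v\int\beta|\psi-v|^2\le C\rho^3\|\nabla\psi\|^2_{L^4(\supp\beta)}\le\rho^3k^CM_n^2\,\Phi_n(1_D).
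$$
Lemma~\ref{l.upper}(b) applies to $a=\frac\gamma21_D$, and $\E|X|\le Ck\gamma$. By Lemma~\ref{l.var}(a), the distant ports therefore contribute at most $\rho^3k^CT^C\bar\m_n$ to the expected error.

For the middle arrow, let $G_\zeta$ be the resolvent containing the term $\zeta\Pi$, and let $\mathsf g=\langle\phi,G_0\phi\rangle$. Then
$$
G_\zeta=G_0-\frac\zeta{1+\zeta\mathsf g}(G_0\phi)(G_0\phi)^\top.
$$
Testing the equation for $G_0\phi$ against $\phi$ gives $\|G_0\phi\|_D\ge c\rho^2/M_n$. Hence $\im\mathsf g\ge c\gamma\rho^4/M_n^2$. So $\zeta/(1+\zeta\mathsf g)$ is bounded and analytic in the lower half-plane, and its Cauchy mean is its value at $-i\gamma$. Substituting $v=1/\zeta$, we see that the truncation of $X$ alters this mean by at most
$$
\frac\gamma\pi\int_{|v|<1/y_k}\frac{dv}{|v+\mathsf g|}\le\frac{Ck\gamma M_n}{1+y_k|\mathsf g|}.
$$
We apply Lemma~\ref{l.var}(b). Indicating $\zeta$ by a superscript, we have $\Phi_n^\zeta(\Pi)=\Phi_n^0(\Pi)/|1+\zeta\mathsf g|^2$. Thus
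$$
\frac{\Phi_n^0(\Pi)}{1+y_k|\mathsf g|}=\frac1{y_k}\int_0^{y_k}\frac{\Phi_n^0(\Pi)}{(1+y|\mathsf g|)^2}\,dy\le\frac1{y_k}\int_0^{y_k}\Phi_n^{-iy}(\Pi)\,dy.
$$
At $\zeta=-iy$, Lemma~\ref{l.upper}(b) applies to $a=(y+\gamma/2)\Pi$. Since $\gamma/y_k=\rho^3$, the distant ports again contribute at most $\rho^3k^CT^C\bar\m_n$.

On all three arrows, the remaining term in \eqref{recenter} contributes at most $Ck\gamma e^{T/2}o_n^2$, by \eqref{weg}. Layer $k$ has $O(\rho_k^{-2})$ terms, so the total error is at most $T^C2^{-ck_0}\bar\m_n+Ce^{T/2}o_n^2$, with $k_0$ the least possible depth. Plain ports have $k_0\ge\log^2\lfloor T\rfloor$ and weight $w(T)/2$. Resonators have $k_0\ge cT^{1/6}$. The lemma follows for large $T_0$.
\end{proof}

It remains to show that the ports capture enough of the wave to pay for these errors. Put $\varpi(s)=e^{-s}w(s)$.

\begin{lemma}\label{l.lower}
If $M_1$ is large enough, then $\sum_n\varpi(s(n))\bar\m_n\le C(\E\Q_s(F)+\D(F))$.
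\end{lemma}

\begin{proof}
By Lemma~\ref{l.upper}(a), the event $M_n>M_1/2$ contributes at most $C_2\bar\m_n/M_1$ to $\m_n$, with $C_2$ independent of $M_1$.

Let $T=\lceil s(n)\rceil+1$, and let $b$ be the sum of the plain absorbers with mark $T$ at the eight neighbors of $n$. Let $\psi'$ be the wave from $\sigma_n$ with the extra absorption $u_n+b$. Put $\alpha=\|u_n^{1/2}\psi'\|_2^2$ and $\alpha'=\|b^{1/2}\psi'\|_2^2$. On $\mathcal G=\{M_n\le M_1\}$ all nine cells are closed, because $T_0>M_1$. By \eqref{cm} and the upper bound in Lemma~\ref{l.avg}(c),
$$
\E(\Phi_n^+(u_n);\,M_n\le M_1/2)\le C\,\E(\alpha+\alpha';\,\mathcal G).
$$
We split $\mathcal G$ into two parts.

Suppose $\alpha'\ge\alpha$. Then the absorber $a$ of some neighbor $n'$ receives flux at least $(\alpha+\alpha')/16$. By Lemma~\ref{l.avg}(c), its flux remains at least $c(\alpha+\alpha')$ on average when the absorption $u_n+b-a$ is replaced by the potential $t(u_n+b-a)$, $|t|\le1$. The result is a configuration of the $s$-system in which $n'$ is an open plain port with mark in $(T,T+1)$. By \eqref{cm}, its weight is at least $c\varpi(s(n))$ times that of the original configuration.

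Suppose $\alpha'<\alpha$. By Proposition~\ref{p.res} and Lemma~\ref{l.avg}(c), some resonator at $n$ receives average flux at least $e^{-C\log^2T}\alpha$ once the absorption $u_n-\theta_n+b$ is replaced by $t(u_n-\theta_n+b)$. This is again a configuration of the $s$-system. Its relative weight is at least $e^{-T-C\log^2T}$, and $e^{-2C\log^2T}\ge w(T)$.

Combining the two cases with \eqref{recenter} and \eqref{weg}, we obtain
$$
\varpi(s(n))\m_n\le\frac{C_2}{M_1}\varpi(s(n))\bar\m_n+C\sum_{|n'-n|\le1}\big(\E\Phi_{n'}(a_{n'})+o_{n'}^2\big).
$$
The function $\log\varpi(s(n))$ is $2$-Lipschitz. So after summation over $n$, the first term on the right can be absorbed if $M_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.comp}]
We may assume that the two masks being compared differ at finitely many cells. Indeed, along the masks $\min(s',\max(s,j-|n|))$ the resolvents converge strongly as $j\to\infty$, and Fatou's lemma applies.

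Close the cells in the order given by the masks $s_t=\min(s',s+t)$. The data $\tilde F$ do not depend on the closing potentials that are used. The marks have intensity $e^{-T}dT\,\nu_T$, and the cells are conditionally independent. So Lemmas~\ref{l.close} and \ref{l.lower} give
$$
\E\Q_{s_t}(\tilde F)\le\E\Q_s(\tilde F)+C\int_0^t\frac{\E\Q_{s_v}(F)+\D(F)}{(\inf s+v)^2}\,dv.
$$
First take $\tilde F=F$ and start from the constant mask $T_0$. Gronwall's inequality and \eqref{init} give the first assertion. Inserting it into the integral gives the second.
\end{proof}

\section{The Conductivity Is Zero}\label{s.zero}

Let $F^R(n)=(R-|n|)_+$. For constant masks $s$ define
$$
\sigma(s)=\limsup_{R\to\infty}\limsup_{\eta\to0}\sup_WR^{-2}\,\E\Q_s(F^R).
$$
By Proposition~\ref{p.comp}, $\sigma$ is bounded and $\sigma(s')\le\sigma(s)+C/s$ for $s'\ge s$. Hence $\sigma_*=\lim_{s\to\infty}\sigma(s)$ exists.

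\begin{prop}\label{p.zero}
We have $\sigma_*=0$.
\end{prop}

\begin{proof}
Fix a small $\delta>0$. We choose, in this order, a large $K$, $\lambda=K^2/\delta$, a small $\varepsilon$, large $s$, $d$, $\ell$, $s'$, $R$, a small $\eta$, and $W$. The constants $C$ below do not depend on these choices. With $F=F^R$ we can arrange that $1/s\le\varepsilon^2$ and
\begin{equation}\label{sat}
\E\Q_s(F)\le(\sigma_*+\varepsilon^2)R^2,\qquad \E\Q_{s'}(F)\ge(\sigma_*-\varepsilon^2)R^2.
\end{equation}

Let $L=K^2\ell$. Consider the centers $z$ with $|z|\le2R$ in a translate of $20L\Z^2$. Call $4\ell\le|n-z|\le3L$ the \emph{moat} of $z$. Let $s_1\ge s$ be a mask with maximum $10\log L$, which takes this value on the moats and equals $s$ outside the annuli $3\ell<|n-z|<4L$.

Define $\phi_z$ and $\gamma_z$ by multiplying $F-F(z)$ with piecewise linear cutoffs. For $\phi_z$ the cutoff is $1$ on $|n-z|\le4\ell$ and vanishes beyond $5\ell$. For $\gamma_z$ it is $1$ on $3L\le|n-z|\le8L$ and vanishes outside $2L\le|n-z|\le9L$. Both functions are $C$-Lipschitz. Put $F_z=\phi_z+\gamma_z$.

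\emph{Step 1: the first variations are small.} Let
$$
\tilde F=F-\varepsilon\sum_z\operatorname{sgn}\big(\Q_{s_1}(F,\phi_z)\big)\phi_z.
$$
Its increments are dominated by those of the vector $2(F,(\phi_z)_z)$. Two applications of Proposition~\ref{p.comp} give
$$
\E\Q_{s'}(\tilde F)\le\E\Q_s(F)-2\varepsilon\sum_z\E|\Q_{s_1}(F,\phi_z)|+C\varepsilon^2R^2.
$$
By \eqref{weg}, $\E\Q_{s'}(\tilde F-F)\le C\ell^2R^2(e^{-s'/2}+\eta)\le\varepsilon^4R^2$. So \eqref{sat} implies $\sum_z\E|\Q_{s_1}(F,\phi_z)|\le C\varepsilon R^2$.

We may replace $F$ by $F_z$ in this bound. A pair $n,n'$ contributes to the difference only if one end is in the moat, or if it joins $|n-z|\le4L$ to $|n'-z|\ge8L$. By \eqref{weg} and Lemma~\ref{l.screen}, these pairs have total expected weight at most $CL^{-3}$ for each $z$. Each contributes at most $C\ell c_{nn'}(|F_n-F_{n'}|+L)$, and does so for at most two centers. By Cauchy--Schwarz the total difference is at most $CR^2/L$.

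Thus all but a fraction $\delta$ of the centers are \emph{good}, in the sense that
\begin{equation}\label{good}
\E|\Q_{s_1}(F_z,\phi_z)|\le C\varepsilon L^2/\delta.
\end{equation}

\emph{Step 2: an analytic function.} Fix a good $z$ and write $\phi=\phi_z$. Let $b$ be the ring $b_{K\ell}$ centered at $z$. For the ports of the $s_1$-system put
$$
S(\zeta)=1+2iY^*(H-iA+\zeta b)^{-1}Y,\qquad\im\zeta\le0.
$$
This is a contraction, and it is unitary for real $\zeta$. The value $S_0=S(-i)$ corresponds to adding $b$ to the background absorption, which \eqref{floor} allows. The quantity $\tau=\tr(1-S_0^*S_0)$ is the total flux between $b$ and the ports.

Apply Proposition~\ref{p.comp} to a logarithmic profile that equals one on the ring and zero outside the moat. Use \eqref{weg} for the ports in the moat. This gives $\E\tau\le C/\log K+CL^{-3}$, and it is here that dimension two is essential. Applying the proposition also to $\phi$ and $F_z$, we find that with probability at least $3/4$ the ring is regular and
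\begin{equation}\label{event}
\tau\le\delta,\qquad\|[S_0,\phi]\|_2\le C\ell,\qquad\|[S_0,F_z]\|_2\le CL.
\end{equation}

On this event $S_0=\mathsf U|S_0|$ with $\mathsf U$ unitary, and $\mathsf U^*S(\zeta)-1$ is trace class. Let $\mathsf D(\zeta)=\det(\mathsf U^*S(\zeta))$. Then $J=\mathsf DS^{-1}$ extends analytically. It has norm at most one, because all singular values of $S$ are at most one. Also $\mathsf D(-i)^2\ge1-\tau$. Define
$$
\Xi(\zeta)=\tfrac12\tr\big([S,F_z]\,J[S,\phi]J\big)=\tfrac12\mathsf D^2\tr\big([S,F_z][\phi,S^{-1}]\big).
$$
This function is analytic and grows at most polynomially. For real $t$, $|\Xi(t)|$ equals $|\Q_{s_1}(F_z,\phi)|$ computed with the extra potential $tb$. With $\mu$ the standard Cauchy law, Lemma~\ref{l.avg}(a) gives $\int\|S(t)-S_0\|_2^2\,d\mu\le\tau$. Hence $\int|\Xi|\,d\mu\le CL^2$.

Outside an event of probability $CL^{-8}$, the cells of the ring carry their final Gaussian coordinates. For $|t|\le1$, adding $tb$ translates these by a vector of length at most $C\lambda$. So by \eqref{good},
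$$
\PP\big(|\Xi(t)|>\sqrt\varepsilon L^2\big)\le e^{C\lambda^2}\big(\sqrt\varepsilon/\delta+L^{-8}\big)^{1/2}.
$$
For small $\varepsilon$ it follows that, outside a further event of probability $1/4$, we have $|\Xi|\le\sqrt\varepsilon L^2$ on a set of $\mu$-measure $1/4$. Subharmonicity of $\log|\Xi|$ now gives
\begin{equation}\label{center}
|\Xi(-i)|\le C\varepsilon^{1/8}L^2\le\delta\ell^2.
\end{equation}

We next compute $\Xi(-i)$. Since $\|S_0^{-1}-S_0^*\|_1\le2\tau$, \eqref{event} gives
$$
\tr\big([S_0,\phi][\phi,S_0^{-1}]\big)=\|[S_0,\phi]\|_2^2+O(\delta\ell^2).
$$
The ring separates the supports of $\phi$ and $\gamma_z$. By Lemma~\ref{l.ring}, the block of $S_0$ between them has Hilbert--Schmidt norm at most $C/\lambda$. The corresponding block of $S_0^{-1}$ has Hilbert--Schmidt norm at most $C$. Therefore
$$
\big|\tr\big([S_0,\gamma_z][\phi,S_0^{-1}]\big)\big|=\big|\tr(S_0\gamma_zS_0^{-1}\phi)+\tr(\gamma_zS_0\phi S_0^{-1})\big|\le\frac{C\ell L}\lambda=C\delta\ell^2.
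$$
Together with \eqref{center}, this shows that $\|[S_0,\phi]\|_2^2\le C\delta\ell^2$ with probability at least $1/2$.

\emph{Step 3: from probability to expectation.} Let
$$
Z_n=\sum_{|n'-n|\le d}c_{nn'}|F_n-F_{n'}|^2,\qquad Z(z)=\sum_{|n-z|\le\ell}Z_n.
$$
In the system with the absorbing ring, $Z(z)\le\|[S_0,\phi]\|_2^2$. By Lemma~\ref{l.screen}, for large $d$ each $Z_n$ is within $\delta$ in $L^1$ of a local version. That version is the same as for the constant mask $s$ without the ring.

The local versions have dependence range $O(d)$ and are bounded in $L^{4/3}$ by \eqref{ui}. They therefore obey the law of large numbers as $\ell\to\infty$, uniformly in the later choices. Hence, for the constant mask $s$, we have $\E Z(z)\le C\delta\ell^2$ at good centers. At the other centers $\E Z(z)\le2\E\Q_s(\phi_z)\le C\ell^2$.

Sum over $z$ and average over the translates of $20L\Z^2$. This gives $\sum_n\E Z_n\le C\delta R^2$. By Lemma~\ref{l.screen}, pairs with $|n-n'|>d$ contribute at most $\delta R^2$ to $\E\Q_s(F)$. So $\E\Q_s(F)\le C\delta R^2$. Proposition~\ref{p.comp} and \eqref{sat} now give $\sigma_*\le C\delta$, and $\delta$ was arbitrary.
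\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.cond}]
Let $\Theta=\min(1,F^{6R}/2R)$. It equals $1$ for $|n|\le4R$ and $0$ for $|n|\ge6R$. For fixed $s$ we have $\E\Q_s(\Theta)\le9\sigma(s)+o(1)$ as $\eta\to0$ and then $R\to\infty$. By Lemma~\ref{l.screen}, this remains true when $b_R+b_{8R}$ is added to the background absorption. By Proposition~\ref{p.comp}, the system with constant mask $10\log R$ then satisfies
$$
\E\|b_R^{1/2}Gb_{8R}^{1/2}\|_2^2\le9\sigma(s)+C/s+o(1).
$$
With probability tending to one, all cells with $|n|\le20R$ are closed and both rings are regular. In that case two applications of Lemma~\ref{l.ring} give $\tau_R\le C\|b_R^{1/2}Gb_{8R}^{1/2}\|_2$. Let $s\to\infty$ and use Proposition~\ref{p.zero}.
\end{proof}

\begin{appendix}

\section{The High Barrier Limit of a Resonator}\label{s.A}

Take $n=0$. In this appendix constants may depend on $M_1$. Let the real potential $v_0$ be bounded by $CM_1$ on $|x|\le3/2$. Choose $r$ so small that $-\Delta-CM_1-1$ is coercive on $D_{9r}$ with Dirichlet conditions.

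Let $p_1\ge0$ be a smooth radial bump in $D_{3r}\setminus D_{2r}$, and let $0\le p_2\le1$ be a smooth bump in $D_{r/2}$. Let $G_D$ be the Dirichlet Green function of $-\Delta+v_0+hp_1$ on $D_{5r}$. It is positive. Put $\mathcal A=D_{4.8r}\setminus D_{3.2r}$ and $\epsilon=G_D(0,(4r,0))$. Then
\begin{equation}\label{tunnel}
G_D\asymp\epsilon\ \text{ on }D_r\times\mathcal A,\qquad e^{-C\sqrt h}\le\epsilon\le Ce^{-c\sqrt h}.
\end{equation}
The first statement is Harnack's inequality in each variable. The lower bound on $\epsilon$ follows from a Harnack chain with steps $h^{-1/2}$, and the upper bound from Agmon's estimate.

Let $1/\Lambda_0\asymp1$ be the top eigenvalue of $p_2^{1/2}G_Dp_2^{1/2}$. Its positive eigenfunction gives $\varphi=G_Dv$ with $v=\Lambda_0p_2\varphi$ and $\|v\|=1$. Since $v$ is bounded and nonnegative, $\varphi\asymp\epsilon$ on $\mathcal A$.

Choose $k_0$ with $2^{-k_0}\le\epsilon^2<2^{1-k_0}$, and round $\Lambda_0$ down to $\Lambda\in2^{-k_0}\Z$. Let $\gamma_0=2^{-\lceil\log^2T\rceil}$ and $\delta=\gamma_0^{C_3}$, with $C_3$ large. The list of functions $q'$ consists of
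$$
\pm\delta^{m+1}u((\cdot-y)/\delta),\qquad y\in\delta\Z^2\cap(D_{5.5r}\setminus D_{3.6r}).
$$
This completes the definition of a resonator. We denote its absorber by $a$.

\begin{prop}\label{p.res}
Let $b$ be the sum of the plain absorbers with mark $T$ at the eight neighbors of $0$. Suppose that on $|x|\le3/2$ the potential is $v_0$ and the absorption is $u_0+b+\eta(x)$, with $0\le\eta(x)\le e^{-\sqrt{T-2}}$. Let $\psi'$ be a wave with source outside this square, and assume $\|b^{1/2}\psi'\|_2^2\le\alpha:=\|u_0^{1/2}\psi'\|_2^2$.

Then for some $q'$ in the list, the wave $\psi$ obtained by adding $hp_1-\Lambda p_2+q'$ to the potential and $a-\theta_0$ to the absorption satisfies
$$
\|a^{1/2}\psi\|_2^2\ge\gamma_0^C\alpha,\qquad\|(u_0-\theta_0+b)^{1/2}\psi\|_2^2\le\gamma_0^{-C}\alpha.
$$
\end{prop}

\begin{proof}
For large $T$ we have $\eta(x)\le\epsilon^2$. Let $G_{q'}$ and $\psi_{q'}$ be the resolvent and the wave when only $hp_1+q'$ is added and $\theta_0$ is removed. Coercivity bounds a solution on $D_{7r}$ by its source and its norm on $D_{8r}\setminus D_{7r}$. The absorption is at least $c$ on the rest of the unit square. So \eqref{ward} gives $\|\chi_0G_{q'}\chi_0\|\le C$, uniformly in $h$.

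\emph{The emitted wave.} Let $\zeta$ be a cutoff equal to $1$ on $D_{3.5r}$ and supported in $D_{4.5r}$. Then $G_{q'}v=\zeta\varphi+e$, where $e$ has a source of size $O(\epsilon)$. Thus $\|\chi_0e\|\le C\epsilon$. The function $(-\Delta+v_0+hp_1)(\zeta e)$ is $O(\epsilon)$ on $\mathcal A$ and $O(\epsilon^2)$ elsewhere. By \eqref{tunnel},
\begin{equation}\label{quasi}
\|G_{q'}v-\varphi\|_{D_r}\le C\epsilon^2.
\end{equation}

The function $\omega=G_0v/\epsilon$ is bounded in $C^1$ on $D_{6r}\setminus D_{3.5r}$. The maximum principle gives $|\omega-\varphi/\epsilon|\le C\max_{\partial D_{5r}}|\omega|+C\epsilon$ on $D_{5r}$. Since $\varphi/\epsilon\ge c$ on $\mathcal A$, we have $|\omega|\ge c$ somewhere on $\partial D_{4r}\cup\partial D_{5r}$. Hence $|\omega|\ge c$ on a disc $D'\subset D_{5.4r}\setminus D_{3.7r}$ of radius $c$.

\emph{The incoming wave.} The resolvent identity and \eqref{ward} give
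$$
\|(u_0+b)^{1/2}\psi_0\|_2^2\le Ch^2\alpha,\qquad\|u_0^{1/2}\psi_0\|_2^2\ge c\alpha/h^2.
$$
So $\|\psi_0\|^2_{|x|\le3/2}\le\gamma_0^{-2}\alpha$. By coercivity, $\|\psi_0\|^2_{\supp u_0\setminus D_{4r}}\ge\gamma_0\alpha$. A bounded number of applications of \eqref{three} outside $D_{3r}$ yields $\|\psi_0\|_{D'}^2\ge\gamma_0^C\alpha$. The $C^1$ norm of $\psi_0$ near $D'$ is at most $C\gamma_0^{-1}\sqrt\alpha$. For large $C_3$, some $q'$ in the list therefore satisfies
$$
\Big|\int q'\omega\psi_0\Big|\ge\delta^{m+3}\gamma_0^C\sqrt\alpha.
$$
Now
$$
\frac1\epsilon\int v\psi_{\pm q'}=\frac1\epsilon\int v\psi_0\mp\int q'\omega\psi_0+O(\delta^{2m+2}\gamma_0^{-1}\sqrt\alpha).
$$
After choosing the sign of $q'$, and with a larger $C$, we get $|\int v\psi_{q'}|\ge\epsilon\gamma_0^C\sqrt\alpha$.

\emph{The resonance.} Pair the identity $\psi=\psi_{q'}+G_{q'}(\Lambda p_2+ia)\psi$ with $v$:
$$
\int v\psi_{q'}=\int\Big[(\Lambda_0-\Lambda)p_2\varphi-ia\varphi-(G_{q'}v-\varphi)(\Lambda p_2+ia)\Big]\psi.
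$$
We have $\epsilon^2p_2\le2a\le4\epsilon^2$. So by \eqref{quasi}, the right side is at most $C\epsilon\|a^{1/2}\psi\|_2$ in norm. This proves the first bound.

For the second, write $\psi=(1-\vartheta)\psi_0-G[\Delta,\vartheta]\psi_0$, with $\vartheta=1$ on $D_{7r}$ and supported in $D_{8r}$. The absorption is at least one on $\supp\nabla\vartheta$, so \eqref{ward} applies.
\end{proof}

\section{Averaging and A Priori Bounds}\label{s.B}

Let $b\ge0$ be a bounded function of compact support. Put $G_\zeta=(H-iA+\zeta b)^{-1}$ for $\im\zeta\le0$, and $d\mu=dt/\pi(1+t^2)$.

\begin{lemma}\label{l.avg}
{\rm(a)} $\int_\R\|A^{1/2}G_tb^{1/2}K\|_2^2\,dt\le\pi\|K\|_2^2$.

{\rm(b)} For $0<p<1$ and a bounded probability density $\varrho$,
$$
\int\|K_1b^{1/2}G_tb^{1/2}K_2\|_2^p\,\varrho(t)\,dt\le C_p\big(\|\varrho\|_\infty\|K_1\|_2\|K_2\|_2\big)^p.
$$

{\rm(c)} Let $0\le a\le A$ have compact support. Put $\alpha=\|a^{1/2}G_{-i}\sigma\|_2^2$ and $\alpha'=\|b^{1/2}G_{-i}\sigma\|_2^2$. Then
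$$
\frac{\alpha^2}{8(\alpha+\alpha')}\le\int_{-1}^1\|a^{1/2}G_t\sigma\|_2^2\,d\mu\le\int_\R\|a^{1/2}G_t\sigma\|_2^2\,d\mu\le2(\alpha+\alpha').
$$
\end{lemma}

\begin{proof}
The function $\langle v,b^{1/2}G_{-z}b^{1/2}v\rangle$ is Herglotz and bounded by $\|v\|^2/\im z$. Together with \eqref{ward} this gives (a).

Part (b) follows from \cite[Lemma~3.1]{AENSS}, applied to the Birman--Schwinger representation of $b^{1/2}G_tb^{1/2}$. That lemma states that for maximally dissipative $B$, the set of $t$ with $\|K_1(B-t+i0)^{-1}K_2\|_2>y$ has measure at most $C\|K_1\|_2\|K_2\|_2/y$.

The upper bound in (c) follows from (a) and $G_t=G_{-i}-(t+i)G_tbG_{-i}$. For the lower bound, subharmonicity gives $\log\alpha\le\int\log\|a^{1/2}G_t\sigma\|_2^2\,d\mu$. Apply Jensen's inequality on $[-1,1]$ and on its complement, each of which has measure $1/2$.
\end{proof}

\begin{lemma}\label{l.apriori}
Let $b=\sum_{|n'-n|\le1}u_{n'}$. Suppose that $H-iA+\Delta$ maps $L^2(|x-n|\le1)$ to itself with norm at most $M$, where $M\ge1$. Then $\int\tr(u_n\im G_t)\,d\mu\le CM^2$. For the operator \eqref{model} we also have $\E\|u_x^{1/2}(H-i\eta)^{-1}u_y^{1/2}\|_2^{1/2}\le C$ for $0<\eta\le1$.
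\end{lemma}

\begin{proof}
Let $\vartheta$ be a cutoff supported in $|x-n|\le1$ and equal to one near $\supp u_n$. Put $P=\vartheta(1-\Delta)^{-1}u_n^{1/2}$. Then
$$
G_tu_n^{1/2}=P+G_tb^{1/2}(K_0+tK_1),\qquad\|P\|_2+\|K_1\|_2\le C,\quad\|K_0\|_2\le CM.
$$
The first bound follows from \eqref{ward} and Lemma~\ref{l.avg}(a). For the second, use this formula at both $x$ and $y$, with $b$ summed over both neighborhoods, and apply Lemma~\ref{l.avg}(b).
\end{proof}

\begin{lemma}\label{l.perc}
Suppose the sites with $5R/4\le|n|\le7R/4$ are declared good or bad with a fixed range of dependence, and each is bad with sufficiently small probability. Then with probability at least $1-Ce^{-cR}$ there is a $1$-Lipschitz function $\mathsf d:\Z^2\to\{0,\dots,\lfloor R/5\rfloor\}$ with the following properties. It vanishes for $|n|\le5R/4$ and equals $\lfloor R/5\rfloor$ for $|n|\ge7R/4$. Of two adjacent sites at which it differs, at least one is good.
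\end{lemma}

\begin{proof}
Adjacent means $|n-n'|=1$. Let $\mathsf d(n)$ be the least number of good sites on a path from the inner square to $n$, not counting its starting point, truncated at $\lfloor R/5\rfloor$. By Peierls' counting argument, with the stated probability at least half of the sites on every self-avoiding crossing are good.
\end{proof}

Finally we recall the three-ball inequality, a consequence of the Carleman estimate for the Laplacian; see \cite{LRL}. There are $C$ and $\kappa\in(0,1)$ such that, if $|\Delta\psi|\le\varrho^{-2}|\psi|$ on $D_{4\varrho}$, then
\begin{equation}\label{three}
\|\psi\|_{D_{2\varrho}}\le C\|\psi\|_{D_\varrho}^\kappa\|\psi\|_{D_{4\varrho}}^{1-\kappa}.
\end{equation}
It extends to the waves used above by summing over components and applying H\"older's inequality.

\end{appendix}

\end{document}
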